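\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\title[Fractional torsion functions in arbitrary domains]{A $P$-function for fractional torsion problems in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp pointwise gradient bound for the Caffarelli--Silvestre extension of a nonnegative function whose fractional Laplacian is bounded from above. The bound holds in every dimension and requires no information on the zero set. It implies that if $u_s$ is the torsion function of $(-\Delta)^s$ in any bounded open set, then $u_s^{1/s}$ is superharmonic and, once normalized, nonincreasing in $s$. In particular, we obtain the optimal lower bound for the mean exit time of a stable process in terms of the mean exit time of Brownian motion.
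\end{abstract}

\maketitle

\section{Introduction} \label{sec_intro}

\subsection{Motivation}

Let $D \subset \mR^n$, $n \geq 1$, be a nonempty bounded open set and let $0 < s \leq 1$. The \emph{torsion function} $u_s$ of $D$ solves
\[
(-\Delta)^s u_s = 1 \text{ in $D$}, \qquad u_s = 0 \text{ in $\mR^n \setminus D$}.
\]
We make no assumptions on $\p D$, and we define $u_s(x) = \mE_x \tau_D$, where $\tau_D$ is the first time $\geq 0$ at which the process with generator $-(-\Delta)^s$ is outside $D$. For $s=1$ this is Brownian motion, and for $s<1$ it is the isotropic $2s$-stable process. If $D$ is the ball $B_R(x_0)$, then by \cite{Getoor}
\begin{equation} \label{ball}
u_s(x) = \kappa_s (R^2 - |x-x_0|^2)_+^s, \qquad \kappa_s = \frac{\Gamma(n/2)}{4^s \Gamma(1+s) \Gamma(n/2+s)}.
\end{equation}
Thus in a ball $u_s$ is a fixed multiple of $u_1^s$. The problem considered in this article is whether an inequality between these two functions persists in a general open set.

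The usual way to compare different orders is subordination. It gives $u_s(x) \geq \mE_x[\tau_D^s]/\Gamma(1+s)$, with the Brownian exit time on the right \cite{SongVondracek}, and it also leads to inequalities between eigenvalues \cite{ChenSong}. However, this lower bound vanishes faster than $u_s$ at the boundary, even in a ball. The dependence on $s$ was studied directly in \cite{JSW}, where the derivative of $u_s$ at $s=0$ was identified and used to estimate $\sup u_s$. For convex planar domains it was shown in \cite{Kulczycki} that $u_{1/2}$ is concave. To our knowledge it was not known whether $u_s \geq c\, u_1^s$ holds with any constant $c > 0$ independent of $D$.

For the Laplacian, sharp pointwise estimates are often proved by means of a \emph{$P$-function}, that is, an expression in a solution and its gradient which obeys a maximum principle \cite{Payne, Weinberger, Modica}. It has been difficult to carry this method over to $(-\Delta)^s$. The analogues of Modica's estimate in \cite{CabreSolaMorales, CabreSire} are restricted to $n=1$. We will construct a $P$-function for the fractional torsion problem in all dimensions, and use it to solve the comparison problem with the best constant.

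\begin{Definition}
For $0 < s \leq 1$ we write $f_s = (u_s/\kappa_s)^{1/s}$. For $x \in D$ we also set
\begin{equation} \label{fzero}
f_0(x) = r^2 \exp\left( \frac{2}{|S^{n-1}|} \int_{D \setminus B_r(x)} \frac{d\xi}{|x-\xi|^n} \right),
\end{equation}
which does not depend on $r$ as long as $B_r(x) \subset D$.
\end{Definition}

Note that $f_1 = 2n u_1$, so that $\Delta f_1 = -2n$ in $D$. Our main theorem is the following.

\begin{Theorem} \label{thm_main}
Let $D \subset \mR^n$ be a bounded open set. Then for $0 < s < 1$ one has
\begin{equation} \label{superharmonic}
\Delta f_s \leq -2n \quad \text{in $D$}.
\end{equation}
Moreover, whenever $0 \leq s < t \leq 1$ one has
\begin{equation} \label{monotone}
f_s \geq f_t \quad \text{in $D$}.
\end{equation}
Both inequalities are equalities for balls. If equality holds in \eqref{monotone} at one point, then $D$ differs from a ball by a set of measure zero.
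\end{Theorem}

In terms of exit times, \eqref{monotone} contains the two-sided bound
\[
\kappa_s (2n\, u_1)^s \leq u_s \leq \kappa_s f_0^s \quad \text{in $D$}.
\]
The left inequality transfers any lower bound for $u_1$, such as a Hopf lemma, to all orders $s$. The right one is purely geometric. If $D$ is star-shaped with respect to $x$, then $f_0(x)^{1/2}$ is the geometric mean over all directions of the distance from $x$ to $\p D$. The function $1/f_0$ is the interior exponential transform of Gustafsson and Putinar. Differential inequalities for exponential transforms were proved in \cite{GustafssonPutinar, Tkachev}, and \eqref{superharmonic} may be regarded as a counterpart of these results for $s>0$.

The theorem also gives information at singular boundary points. Let $\mathcal{C} \subset \mR^n \setminus \{0\}$ be a nonempty open cone and let $0<s<1$. By \cite[Theorem 3.2]{BanuelosBogdan} there is a locally bounded function $H$, positive in $\mathcal{C}$ and zero elsewhere, such that the $2s$-stable process $X$ satisfies
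\begin{equation} \label{martin}
H(x) = \mE_x H(X_{\tau_G}) \quad \text{for every bounded open $G \subset \mathcal{C}$}.
\end{equation}
It is unique up to a constant factor, and it is homogeneous of some degree $\gamma_s(\mathcal{C}) \in [0,2s)$.

\begin{Corollary} \label{cor_cones}
Let $\sigma = |\mathcal{C} \cap B_1|/|B_1|$. Then
\[
2(1-\sigma) \leq \frac{\gamma_s(\mathcal{C})}{s} \leq \frac{\gamma_t(\mathcal{C})}{t} \qquad \text{for $0 < s < t < 1$}.
\]
\end{Corollary}

\begin{Remark}
For two disjoint cones it follows that $\gamma_s(\mathcal{C}_1) + \gamma_s(\mathcal{C}_2) \geq 2s$, with equality for half spaces. This is the fractional Friedland--Hayman inequality, whose sharp constant was left open in \cite{TVZ, TTV}. We mention it as an illustration and do not claim priority for this special case.
\end{Remark}

\subsection{Extension problem}

We next describe the $P$-function. From now on $0<s<1$ unless stated otherwise.

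\begin{Definition}
A measurable function $u$ on $\mR^n$ is \emph{$s$-admissible} if it does not vanish almost everywhere and $0 \leq u(x) \leq C(1+|x|)^{\gamma}$ for some $C>0$ and $0 \leq \gamma < 2s$.
\end{Definition}

The Caffarelli--Silvestre extension \cite{CaffarelliSilvestre} of such a function to the half space $\mR^{n+1}_+ = \{ (x,y) : y > 0 \}$ is
\[
U(\,\cdot\,,y) = K^s_y * u, \qquad K^s_y(x) = \frac{p_s\, y^{2s}}{(|x|^2+y^2)^{n/2+s}}, \qquad p_s = \frac{\Gamma(n/2+s)}{\pi^{n/2}\Gamma(s)}.
\]
It will be more convenient to work with the functions
\begin{equation} \label{wb}
w = E_s u := \frac{U}{\kappa_s y^{2s}}, \qquad b = -\frac{w_y}{y}.
\end{equation}
The function $w$ is formally harmonic in dimension $n+2+2s$, in the sense that
\begin{equation} \label{Ls}
L_s w := \Delta_x w + w_{yy} + \frac{1+2s}{y} w_y = 0.
\end{equation}
The passage from $U$ to $w$ is Weinstein's correspondence \cite{Weinstein}. Mortazavi \cite{Mortazavi} recently used the level sets of a quotient of this kind to prove an integral inequality for Eshelby inclusions. We also work on the level sets, but we look for a pointwise inequality.

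For the function \eqref{ball} the level sets of $w$ turn out to be confocal ellipsoids. More precisely $w = W_s(\lambda)$, where
\begin{equation} \label{confocal}
\frac{|x-x_0|^2}{1+\lambda} + \frac{y^2}{\lambda} = R^2
\end{equation}
and
\[
W_s(\lambda) = s \int_{\lambda}^{\infty} \mu^{-1-s} (1+\mu)^{-n/2} \,d\mu.
\]
The profile $W_s$ is a decreasing bijection of $(0,\infty)$ which does not involve $R$ or $x_0$. We define $\Phi: (0,\infty) \to (0,\infty)$ by
\begin{equation} \label{Phi}
\Phi(W_s(\lambda)) = -2\lambda W_s'(\lambda) = 2s \lambda^{-s} (1+\lambda)^{-n/2}.
\end{equation}
Differentiating \eqref{confocal} gives $|\nabla \lambda|^2 = 2\lambda \lambda_y/y$. Hence the quantity
\begin{equation} \label{P}
P = \frac{|\nabla w|^2}{b} - \Phi(w)
\end{equation}
vanishes identically for every ball. This is our $P$-function.

\subsection{Main results for subsolutions}

The sign of $P$ is determined by the two constraints $u \geq 0$ and $(-\Delta)^s u \leq 1$ alone, the second being understood in the sense of distributions in $\mR^n$. Both constraints survive mollification, and for this reason the boundary of $D$ never has to be examined.

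\begin{Theorem}[Gradient bound] \label{thm_gradient}
Let $u$ be $s$-admissible. If $(-\Delta)^s u \leq 1$ in $\mR^n$, then
\[
|\nabla w|^2 \leq \Phi(w)\, b \quad \text{in $\mR^{n+1}_+$}.
\]
If $(-\Delta)^s u \leq 0$ in $\mR^n$, then $|\nabla w|^2 \leq 2s\, w b$, or equivalently
\[
|\nabla U|^2 \leq \frac{2s}{y}\, U U_y \quad \text{in $\mR^{n+1}_+$}.
\]
\end{Theorem}

The second bound is an equality for $u = (x_1)_+^s$. The gradient bound allows us to turn a solution of order $s$ into a supersolution of any higher order $t \leq 1$.

\begin{Theorem}[Change of order] \label{thm_order}
Let $m \in \{0,1\}$, and let $u$ be $s$-admissible with $(-\Delta)^s u \leq m$ in $\mR^n$. Suppose that $u$ is smooth and positive near $x$ and that $(-\Delta)^s u(x) = m$. If $s < t \leq 1$ and $v = \kappa_t (u/\kappa_s)^{t/s}$, then
\[
(-\Delta)^t v(x) \geq m.
\]
If equality holds with $m=1$ and $t<1$, then $u$ is almost everywhere equal to the torsion function of a ball.
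\end{Theorem}

\begin{Remark}
Let $u$ be continuous, $s$-admissible and $s$-harmonic in $\{u>0\}$. If $\beta$ is smooth, convex, Lipschitz and zero near $0$, then $\beta(u)$ is smooth and $(-\Delta)^s \beta(u) \leq 0$. Letting $\beta(r) \to r_+$ we get $(-\Delta)^s u \leq 0$ in $\mR^n$. Theorem \ref{thm_order} then shows that $u^{1/s}$ is superharmonic in $\{u>0\}$. This covers global solutions of the thin one-phase problem with the natural growth $|x|^s$. The example $(x_1)_+^s$ shows that the power $1/s$ cannot be increased.
\end{Remark}

\subsection{Open problems}

Our $P$-function does not reproduce all of the classical theory. In particular, we have not been able to decide the following.
\begin{itemize}
\item
If $D$ is smooth, does $|\nabla f_s|^2 + 4 f_s$ attain its maximum on $\p D$? For $s=1$ this is the maximum principle used in \cite{Weinberger}.
\item
Is there a version of Theorem \ref{thm_main} for stable operators that are not rotation invariant?
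\item
Does \eqref{monotone} extend to orders $t>1$ in domains where $u_t$ is positive?
\end{itemize}

\subsection*{Organization of article}

Section \ref{sec_extension} collects the boundary expansions of $w$ and the properties of $W_s$ and $\Phi$. In Section \ref{sec_gradient} we derive an elliptic equation for $P$, show that $P \leq 0$, and treat the case $P \equiv 0$. Extensions of different orders are compared in Section \ref{sec_order}. Section \ref{sec_proofs} contains the proofs of the results stated above.

\section{Boundary expansions and the model profile} \label{sec_extension}

We will use the constant
\[
c_s = \frac{\Gamma(1-s)\Gamma(n/2+s)}{\Gamma(n/2)}.
\]
With this notation the usual formula for the fractional Laplacian reads
\begin{equation} \label{singular}
(-\Delta)^s u(x) = \frac{p_s}{\kappa_s c_s} \,\mathrm{p.v.} \int_{\mR^n} \frac{u(x)-u(\xi)}{|x-\xi|^{n+2s}} \,d\xi.
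\end{equation}
Besides $w$ and $b$ we need the weighted normal derivative
\begin{equation} \label{V}
V = -\kappa_s^{-1} y^{1-2s} U_y = y^2 b - 2s w.
\end{equation}

\begin{Lemma} \label{lemma_extension}
Let $u$ be $s$-admissible and let $w = E_s u$.
\begin{enumerate}
\item[(a)]
The functions $w$ and $b$ are smooth and positive, $L_s w = 0$, and $|\nabla w|^2 \leq (n+2s) w b$.
\item[(b)]
If $u$ is a Schwartz function, then $V(\,\cdot\,,y) = 2s c_s K^{1-s}_y * (-\Delta)^s u$.
\item[(c)]
If $u$ is smooth near $x$ and $q = u/\kappa_s$, then as $y \to 0$
\begin{align*}
w(x,y) &= q(x) y^{-2s} - c_s (-\Delta)^s u(x) + O(y^{2-2s}), \\
\nabla_x w(x,y) &= (\nabla q(x) + o(1))\, y^{-2s}, \\
V(x,y) &= 2s c_s (-\Delta)^s u(x) + \Big( \frac{\Delta q(x)}{2(1-s)} + o(1) \Big) y^{2-2s}.
\end{align*}
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Write $r^2 = |x-\xi|^2+y^2$ and $d\nu = (p_s/\kappa_s) u(\xi) \,d\xi$. Then
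\[
w = \int r^{-n-2s} \,d\nu, \qquad b = (n+2s) \int r^{-n-2s-2} \,d\nu,
\]
and $|\nabla w| \leq (n+2s) \int r^{-n-2s-1} \,d\nu$. The claims follow from $L_s r^{-n-2s} = 0$ and the Cauchy--Schwarz inequality.

(b) The Fourier transform of $K^s_y$ is $\varphi_s(y|\xi|)$, where $\varphi_s(r) = \frac{2^{1-s}}{\Gamma(s)} r^s \mathcal{K}_s(r)$ and $\mathcal{K}_s$ is the modified Bessel function of the second kind. The identity $(r^s \mathcal{K}_s)' = -r^s \mathcal{K}_{1-s}$ gives
\[
-r^{1-2s} \varphi_s'(r) = \frac{2^{1-2s}\Gamma(1-s)}{\Gamma(s)} \varphi_{1-s}(r) = 2s \kappa_s c_s\, \varphi_{1-s}(r).
\]
This proves (b), for Schwartz functions of any sign.

(c) We claim that at the point $x$, as $y \to 0$,
\[
U \to u, \qquad \nabla_x U \to \nabla u, \qquad \Delta_x U \to \Delta u, \qquad V \to 2s c_s (-\Delta)^s u.
\]
These statements are linear in $u$, so after using a cutoff there are two cases to consider. If $u \in C^\infty_c(\mR^n)$, they follow from (b) and the fact that $K^s_y$ and $K^{1-s}_y$ are approximate identities. If $u$ vanishes near $x$, then $w$ is a smooth function of $(x,y^2)$ near $(x,0)$. The first three limits are then zero, and $V \to -2s\, w(x,0) = 2s c_s (-\Delta)^s u(x)$ by \eqref{singular}.

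The claim gives the formula for $\nabla_x w$. Equation \eqref{Ls} can be written as $V_y = \kappa_s^{-1} y^{1-2s} \Delta_x U$, and integrating from $0$ to $y$ gives the formula for $V$. One more integration, this time of $\p_y (y^{2s} w) = -y^{2s-1} V$, gives the formula for $w$.
\end{proof}

The same constant $c_s$ appears in the expansion of the profile $W_s$. This coincidence is responsible for the sharpness of our results.

\begin{Lemma} \label{lemma_profile}
Let $a = W_s(\lambda)$ and $\theta = n\lambda/(1+\lambda)$. Then
\begin{equation} \label{Phi_ode}
\Phi'(a) = 2s + \theta, \qquad \Phi(a) \Phi''(a) = \frac{2}{n}\theta^2 - 2\theta < 0.
\end{equation}
One has $W_s(\lambda) \leq \lambda^{-s}$ and $\Phi(a) > 2sa$. Moreover,
\begin{align}
W_s(\lambda) + c_s &= \lambda^{-s}(1 + O(\lambda)) && \text{as $\lambda \to 0$}, \label{W_exp} \\
2s(a + c_s) - \Phi(a) &= \Big( \frac{ns}{1-s} + o(1) \Big) a^{1-1/s} && \text{as $a \to \infty$}. \label{Phi_exp}
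\end{align}
\end{Lemma}

\begin{proof}
By \eqref{Phi} we have $d\lambda/da = -2\lambda/\Phi$. Therefore $\Phi' = -2\lambda \,\p_\lambda \log \Phi = 2s+\theta$ and $\Phi \Phi'' = -2\lambda\, \p_\lambda \theta = -2n\lambda/(1+\lambda)^2$, which is \eqref{Phi_ode}.

An integration by parts shows that
\[
W_s(\lambda) = \lambda^{-s}(1+\lambda)^{-n/2} - \frac{n}{2} \int_\lambda^\infty \mu^{-s} (1+\mu)^{-n/2-1} \,d\mu,
\]
and the two inequalities follow. At $\lambda = 0$ the subtracted term equals $\frac{n}{2} B(1-s, n/2+s) = c_s$. Thus
\[
a + c_s - \frac{\Phi(a)}{2s} = \frac{n}{2} \int_0^\lambda \mu^{-s} (1+\mu)^{-n/2-1} \,d\mu = \frac{n}{2(1-s)} \lambda^{1-s} (1+O(\lambda)).
\]
This implies \eqref{W_exp}. In particular $\lambda a^{1/s} \to 1$ as $a \to \infty$, and \eqref{Phi_exp} follows.
\end{proof}

\section{The $P$-function} \label{sec_gradient}

\subsection{Hodograph transform}

Let $u$ be $s$-admissible. Since $w_y < 0$, the map $(x,y) \mapsto (x,w(x,y))$ is a diffeomorphism from $\mR^{n+1}_+$ onto an open set. We take $x$ and $a = w$ as new coordinates, and we regard $b$, $P$ and
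\[
g = \frac{y^2}{2}, \qquad \rho = \frac{|\nabla_x w|^2 + w_y^2}{b}
\]
as functions of $(x,a)$. Thus $P = \rho - \Phi(a)$. When applied to functions of $(x,a)$, the symbols $\nabla$ and $\Delta$ denote derivatives in $x$ with $a$ fixed, whereas $\nabla_x$ and $\Delta_x$ are taken with $y$ fixed. The system in the next lemma is a close relative of the one that Donaldson \cite{Donaldson} associated with the level sets of a harmonic function.

\begin{Lemma} \label{lemma_system}
One has
\begin{equation} \label{system}
\rho\, g_a + 2g + |\nabla g|^2 = 0, \qquad \rho_a + \Delta g = 2s.
\end{equation}
\end{Lemma}

\begin{proof}
In terms of $z = y^2/2$ we have $w_z = -b$ and $L_s = \Delta_x + 2z\p_z^2 + (2+2s)\p_z$. Differentiating $g(x,w) = z$ gives
\[
g_a = -1/b, \qquad \nabla_x w = b \nabla g.
\]
Since $w_y^2 = 2g b^2$, we get $\rho = b(2g + |\nabla g|^2)$, which is the first equation.

The chain rule gives $\p_z = -b\,\p_a$ and $\nabla_x = \nabla + b \nabla g\, \p_a$. Using also $\nabla b = b^2 \nabla g_a$, we find
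\[
w_{zz} = b b_a, \qquad \Delta_x w = b \Delta g + 2b^2 \nabla g \cdot \nabla g_a + b b_a |\nabla g|^2.
\]
Hence
\[
0 = b^{-1} L_s w = \Delta g + \big[ b_a (2g + |\nabla g|^2) + 2b \nabla g \cdot \nabla g_a - 2 \big] - 2s.
\]
The expression in brackets is $\rho_a$, because $b g_a = -1$.
\end{proof}

Consider the operator
\[
\mathcal{L} = \rho\, \p_a^2 + 2 \nabla g \cdot \nabla \p_a + b^{-1} \Delta.
\]
It is elliptic, since for $(\xi,\alpha) \in \mR^n \times \mR$
\[
\rho \alpha^2 + 2\alpha \nabla g \cdot \xi + b^{-1} |\xi|^2 = 2bg \alpha^2 + b^{-1} |\xi + \alpha b \nabla g|^2.
\]

\begin{Lemma} \label{lemma_equation}
With $\theta = \theta(a)$ as in Lemma \ref{lemma_profile}, one has
\begin{equation} \label{P_equation}
\mathcal{L} P - 2 \nabla g_a \cdot \nabla P + \Big( 2 - \frac{4\theta + 2P_a}{n} \Big) P_a + \Phi''(a) P = 2 \Big| \nabla^2 g - \frac{\Delta g}{n} I \Big|^2.
\end{equation}
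In particular, $P$ has no positive local maximum.
\end{Lemma}

\begin{proof}
Applying $\Delta$ to the first equation in \eqref{system} gives
\[
g_a \Delta \rho + 2 \nabla \rho \cdot \nabla g_a + \rho \Delta g_a + 2 \Delta g + 2 |\nabla^2 g|^2 + 2 \nabla g \cdot \nabla \Delta g = 0.
\]
By the second equation $\Delta g_a = -\rho_{aa}$ and $\nabla \Delta g = -\nabla \rho_a$. It follows that
\begin{equation} \label{rho_equation}
\mathcal{L} \rho - 2 \nabla g_a \cdot \nabla \rho = 2 \Delta g + \frac{2}{n} (\Delta g)^2 + 2 \Big| \nabla^2 g - \frac{\Delta g}{n} I \Big|^2.
\end{equation}
We now insert $\rho = P + \Phi(a)$. The left hand side becomes $\mathcal{L} P - 2\nabla g_a \cdot \nabla P + (P+\Phi)\Phi''$. On the right we have $\Delta g = 2s - \rho_a = -\theta - P_a$, so that by \eqref{Phi_ode}
\[
2 \Delta g + \frac{2}{n} (\Delta g)^2 = \Phi \Phi'' - \Big( 2 - \frac{4\theta + 2P_a}{n} \Big) P_a.
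\]
This proves \eqref{P_equation}. At a positive local maximum the first derivatives of $P$ vanish, $\mathcal{L} P \leq 0$ and $\Phi'' P < 0$, which contradicts \eqref{P_equation}.
\end{proof}

\subsection{Maximum principle}

To control $P$ near $\{y=0\}$ we first replace $u$ by a smooth function without zeros.

\begin{Lemma} \label{lemma_approx}
Let $u$ be $s$-admissible with $(-\Delta)^s u \leq 1$. There are Schwartz functions $u_j > 0$ and constants $C_j$ such that
\begin{equation} \label{nice}
(-\Delta)^s u_j \leq 1, \qquad |\nabla u_j| \leq C_j u_j,
\end{equation}
and $u_j \to u$ almost everywhere and in $L^1(\mR^n, (1+|x|)^{-n-2s} dx)$.
\end{Lemma}

\begin{proof}
We make three approximations, each of which converges in the weighted $L^1$ norm. The lemma then follows by choosing a diagonal sequence and passing to a subsequence.

First, convolution with a nonnegative mollifier of compact support preserves the hypotheses, so we may assume that $u$ is smooth.

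Second, fix $\gamma'$ with $\gamma < \gamma' < 2s$, where $\gamma$ is the growth exponent of $u$. The function $\phi = (1+|x|^2)^{\gamma'/2}$ satisfies $|(-\Delta)^s \phi| \leq A$ for some $A$. Let $\beta$ be smooth and convex with $\beta = 0$ on $(-\infty,0]$, $0 \leq \beta' \leq 1$ and $|\beta(r) - r_+| \leq \eps$. Then $\beta(u - \eps \phi) \in C^\infty_c(\mR^n)$, and by \eqref{singular} and convexity
\[
(-\Delta)^s \beta(u-\eps\phi) \leq \beta'(u-\eps\phi)\, (-\Delta)^s (u-\eps\phi) \leq 1 + A\eps.
\]
Replacing $u$ by $\beta(u-\eps\phi)/(1+A\eps)$ with $\eps$ small, we may assume that $u \in C^\infty_c(\mR^n)$.

Third, let $\eta = c \exp(-\sqrt{1+|x|^2})$ have integral one. Since $|\nabla \eta| \leq \eta$, the convolution of $u$ with $\delta^{-n} \eta(\,\cdot\,/\delta)$ is a positive Schwartz function that satisfies \eqref{nice}.
\end{proof}

\begin{Lemma} \label{lemma_sign}
If $u$ is $s$-admissible and $(-\Delta)^s u \leq 1$, then $P \leq 0$ in $\mR^{n+1}_+$.
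\end{Lemma}

\begin{proof}
The convergence in Lemma \ref{lemma_approx} implies pointwise convergence of $w$ and its first derivatives. We may therefore assume that $u$ is a positive Schwartz function with $|\nabla u| \leq Cu$. Then
\[
|\nabla_x w| \leq Cw, \qquad w \leq C y^{-2s},
\]
and $U$ is continuous in the closed half space and tends to $0$ at infinity. By Lemma \ref{lemma_extension}(b), the function $V$ is bounded and $V \leq 2s c_s$. Also $V \to 0$ when $|x| \to \infty$ and $y \to 0$, since $(-\Delta)^s u$ is continuous and vanishes at infinity.

By Lemma \ref{lemma_equation} it suffices to show that $\limsup P \leq 0$ along every sequence that leaves all compact subsets of $\mR^{n+1}_+$. We may assume that $w \to \ell \in [0,\infty]$ along the sequence. If $\ell = 0$, Lemma \ref{lemma_extension}(a) gives $P \leq (n+2s) w \to 0$.

Suppose that $\ell > 0$. Then $y \to 0$, because $U$ vanishes at infinity. By \eqref{V},
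\begin{equation} \label{P_upper}
P = \frac{y^2 |\nabla_x w|^2}{2sw + V} + V + 2sw - \Phi(w).
\end{equation}
If $\ell = \infty$, the first term is $O(y^2 w) = O(y^{2-2s})$. The remaining terms are bounded above by $2s(w+c_s) - \Phi(w)$, which tends to $0$ by \eqref{Phi_exp}.

If $0 < \ell < \infty$, then $U \to 0$. Since $u$ is positive, this forces $|x| \to \infty$, and hence $V \to 0$. The first term in \eqref{P_upper} is now $O(y^2)$, and so $P \to 2s\ell - \Phi(\ell) < 0$.
\end{proof}

\subsection{The case of equality}

\begin{Lemma} \label{lemma_rigidity}
If $u$ is $s$-admissible and $P \equiv 0$, then $u = \kappa_s (R^2 - |x-x_0|^2)_+^s$ almost everywhere for some $x_0 \in \mR^n$ and $R>0$.
\end{Lemma}

\begin{proof}
We use $\lambda = W_s^{-1}(a)$ as a coordinate instead of $a$. From \eqref{P_equation} and $\Delta g = -\theta$ we get $\nabla^2 g = -\frac{\lambda}{1+\lambda} I$. Define smooth functions on $\mR^{n+1}_+$ by
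\[
Y = x + \frac{1+\lambda}{\lambda} \nabla g, \qquad Q = \frac{2g}{\lambda} + \frac{|x-Y|^2}{1+\lambda} > 0.
\]
Then $\nabla Y = 0$ and $\nabla Q = 0$. Thus locally $Y$ and $Q$ only depend on $\lambda$, and
\[
2g = \lambda Q(\lambda) - \frac{\lambda}{1+\lambda} |x - Y(\lambda)|^2.
\]
Since $\rho = \Phi$, the first equation in \eqref{system} reads $2\lambda g_\lambda = 2g + |\nabla g|^2$. Inserting the formula for $g$ leaves
\[
Q'(\lambda) + \frac{2}{1+\lambda} (x - Y(\lambda)) \cdot Y'(\lambda) = 0
\]
for $x$ in an open set, whence $Y' = 0$ and $Q' = 0$. The half space is connected, so $Y \equiv x_0$ and $Q \equiv R^2$ are constant. We have shown that $w = W_s(\lambda)$ with $\lambda$ as in \eqref{confocal}.

Now fix $x$ and let $y \to 0$. If $|x-x_0| < R$, then $y^2/\lambda \to R^2 - |x-x_0|^2$. If $|x-x_0| \geq R$, then $y^2/\lambda \leq R^2 \lambda$, so that $y^2/\lambda \leq Ry \to 0$. By Lemma \ref{lemma_profile}, in both cases
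\[
U = \kappa_s y^{2s} W_s(\lambda) \to \kappa_s (R^2 - |x-x_0|^2)_+^s.
\]
Since $U \to u$ almost everywhere, the lemma follows.
\end{proof}

\section{Comparison of extensions} \label{sec_order}

In this section $0<s<t<1$. We let
\[
\Psi = W_t \circ W_s^{-1},
\]
so that $\Psi$ maps the profile of order $s$ to the profile of order $t$. By \eqref{W_exp},
\begin{equation} \label{Psi_exp}
\Psi(a) + c_t = (a+c_s)^{t/s} \big( 1 + O(a^{-1/s}) \big) \quad \text{as $a \to \infty$}.
\end{equation}
Note that if $u$ is $s$-admissible, then $u^{t/s}$ is $t$-admissible.

\begin{Lemma} \label{lemma_compare}
Let $u$ be $s$-admissible with $(-\Delta)^s u \leq 1$, and let $w = E_s u$ and $v = \kappa_t (u/\kappa_s)^{t/s}$. Then the function $h = \Psi(w) - E_t v$ satisfies
\begin{equation} \label{h}
h \geq 0, \qquad L_t h = \frac{2(t-s) \Psi'(w)\, b}{\Phi(w)}\, P \leq 0 \quad \text{in $\mR^{n+1}_+$}.
\end{equation}
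\end{Lemma}

\begin{proof}
With $a = W_s(\lambda)$ we have $\Psi' = \frac{t}{s} \lambda^{s-t} > 0$. Since $d\lambda/da = -2\lambda/\Phi$, it follows that $\Psi'' = 2(t-s)\Psi'/\Phi$. Moreover $L_t w = L_s w - 2(t-s) b = -2(t-s) b$. Therefore
\[
L_t \Psi(w) = 2(t-s) \Psi'(w) \Big( \frac{|\nabla w|^2}{\Phi(w)} - b \Big).
\]
As $L_t E_t v = 0$, this proves the formula for $L_t h$, and the sign comes from Lemma \ref{lemma_sign}.

To prove that $h \geq 0$, assume first that $u$ is a positive Schwartz function. The function $Z = y^{2t} h$ satisfies
\[
\Delta_x Z + Z_{yy} + \frac{1-2t}{y} Z_y = y^{2t} L_t h \leq 0.
\]
By \eqref{Psi_exp}, $y^{2t} \Psi(w)$ extends continuously to $\{y=0\}$ with boundary values $(u/\kappa_s)^{t/s}$. The function $y^{2t} E_t v = \kappa_t^{-1} K^t_y * v$ has the same boundary values and tends to $0$ at infinity. Thus $Z = 0$ on $\{y=0\}$ and $\liminf Z \geq 0$ at infinity, and the minimum principle gives $Z \geq 0$.

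In the general case we apply this to the functions $u_j$ in Lemma \ref{lemma_approx} and to the corresponding $v_j$. By Fatou's lemma,
\[
E_t v \leq \liminf_{j \to \infty} E_t v_j \leq \lim_{j \to \infty} \Psi(E_s u_j) = \Psi(w). \qedhere
\]
\end{proof}

For the equality statements we need the following form of Hopf's lemma.

\begin{Lemma} \label{lemma_hopf}
Let $h \in C^2(\mR^{n+1}_+)$ satisfy $h \geq 0$ and $L_t h \leq 0$. If $h(x,y) \to 0$ as $y \to 0$ for one $x$, then $h \equiv 0$.
\end{Lemma}

\begin{proof}
We may assume that the point in question is $x=0$. If $h \not\equiv 0$, then $h>0$ by the strong minimum principle. Let $y_0 = n^{-1/2}$ and choose $\delta > 0$ so that $h \geq \delta$ on $B_1 \times \{y_0\}$. For $\eps > 0$ the function
\[
\zeta = 1 - |x|^2 + \frac{n}{2+2t} (y^2 - y_0^2) - \eps y^{-2t}
\]
solves $L_t \zeta = 0$. In the cylinder $B_1 \times (0,y_0)$ it is at most $1$, and it is negative on the lateral boundary and near the bottom. Hence $h \geq \delta \zeta$ in the cylinder. Letting $\eps \to 0$ gives $h(0,y) \geq \delta/2$ for $0<y<y_0$, contrary to the assumption.
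\end{proof}

\section{Proofs of main theorems} \label{sec_proofs}

We start with the two results on subsolutions.

\begin{proof}[Proof of Theorem \ref{thm_gradient}]
The first bound is Lemma \ref{lemma_sign}. If $(-\Delta)^s u \leq 0$, it applies to $ku$ for every $k>0$ and gives $|\nabla w|^2 \leq k^{-1} \Phi(kw)\, b$. By \eqref{Phi_exp} the right hand side tends to $2s\,wb$ as $k \to \infty$. The resulting inequality is the same as $|\nabla_x w|^2 \leq -Vb$, and by \eqref{wb} and \eqref{V} this means that $|\nabla_x U|^2 \leq U_y (2sU/y - U_y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_order}]
Write $u = \kappa_s f^s$, so that $v = \kappa_t f^t$. All expansions below are taken at the given point $x$ as $y \to 0$.

Let first $t=1$. For both values of $m$, Theorem \ref{thm_gradient} can be written as
\begin{equation} \label{three_terms}
\frac{|\nabla_x w|^2}{b} + (V - 2s c_s m) + m \big[ 2s(w+c_s) - \Phi(w) \big] \leq 0.
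\end{equation}
Lemma \ref{lemma_extension}(c) and \eqref{V} give $y^{2s} w \to f^s$ and $y^{2+2s} b \to 2s f^s$. We divide \eqref{three_terms} by $y^{2-2s}$ and pass to the limit, using Lemma \ref{lemma_extension}(c), \eqref{Phi_exp} and the assumption $(-\Delta)^s u(x) = m$. The result is
\[
\frac{|\nabla (f^s)|^2}{2s f^s} + \frac{\Delta (f^s)}{2(1-s)} + \frac{mns}{1-s} f^{s-1} \leq 0.
\]
Since $\Delta (f^s) = s f^{s-1} \Delta f - s(1-s) f^{s-2} |\nabla f|^2$, the gradient terms cancel, and we are left with
\[
\frac{s f^{s-1}}{2(1-s)} (\Delta f + 2nm) \leq 0.
\]
As $\kappa_1 = 1/(2n)$, this says that $-\Delta v(x) \geq m$.

Next let $t<1$. If $m=1$, let $h$ be as in Lemma \ref{lemma_compare}. If $m=0$, let $h = w^{t/s} - E_t v$. This function is also nonnegative, as one sees by applying Lemma \ref{lemma_compare} to $ku$, dividing by $k^{t/s}$ and letting $k \to \infty$. Lemma \ref{lemma_extension}(c), applied with the orders $s$ and $t$, gives
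\[
w + m c_s = f^s y^{-2s} (1 + O(y^2)), \qquad E_t v = f^t y^{-2t} - c_t (-\Delta)^t v(x) + O(y^{2-2t}).
\]
Using \eqref{Psi_exp} when $m=1$, we obtain in both cases
\[
0 \leq h(x,y) = c_t \big[ (-\Delta)^t v(x) - m \big] + O(y^{2-2t}).
\]
Hence $(-\Delta)^t v(x) \geq m$. If $m=1$ and equality holds, then $h \equiv 0$ by Lemma \ref{lemma_hopf}. It follows from \eqref{h} that $P \equiv 0$, and Lemma \ref{lemma_rigidity} completes the proof.
\end{proof}

We now turn to torsion functions, and recall some standard facts (see \cite{BBKRSV} for $s<1$). For $0<s\leq 1$ the function $u_s$ is bounded, increases with $D$, and is a positive smooth solution of $(-\Delta)^s u_s = 1$ in $D$. If $D_j \Subset D$ are smooth open sets increasing to $D$, then their torsion functions are continuous in $\mR^n$ and increase to $u_s$.

\begin{Lemma} \label{lemma_torsion}
For $0<s<1$ one has $(-\Delta)^s u_s \leq 1$ in $\mR^n$. Moreover, $f_s(x) \to f_0(x)$ as $s \to 0$ for every $x \in D$.
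\end{Lemma}

\begin{proof}
Let $T_\eps = \exp(-\eps(-\Delta)^s)$. The Markov property at time $\eps$ gives $u_s \leq \eps + T_\eps u_s$ in $\mR^n$. Since $(u_s - T_\eps u_s)/\eps \to (-\Delta)^s u_s$ in the sense of distributions, the first claim follows.

Let $\overline{B}_r(x) \subset D$. By the strong Markov property, \eqref{ball}, and M.~Riesz's formula for the exit distribution from a ball,
\[
f_s(x)^s = r^{2s} + \frac{2 \sin(\pi s)}{\pi |S^{n-1}|} \int_{D \setminus B_r(x)} \frac{r^{2s} f_s(\xi)^s}{(|x-\xi|^2 - r^2)^s} \frac{d\xi}{|x-\xi|^n}.
\]
Comparison with balls gives $\operatorname{dist}(\xi,\p D)^2 \leq f_s(\xi) \leq (\operatorname{diam} D)^2$, so $f_s^s \to 1$ boundedly in $D$. Dominated convergence and \eqref{fzero} now yield $f_s(x)^s = 1 + s \log f_0(x) + o(s)$, which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $0<s<t\leq 1$. By Lemma \ref{lemma_torsion}, Theorem \ref{thm_order} applies to $u_s$ with $m=1$ at every point of $D$. Thus $v = \kappa_t f_s^t$ satisfies
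\begin{equation} \label{supersolution}
(-\Delta)^t v \geq 1 \text{ in $D$}, \qquad v \geq 0 \text{ in $\mR^n$}.
\end{equation}
For $t=1$ this is \eqref{superharmonic}.

Let $u_{t,j}$ be the torsion function of order $t$ of $D_j \Subset D$. The difference $v - u_{t,j}$ is continuous in $\overline{D}_j$, nonnegative outside $D_j$, and a supersolution in $D_j$. By the minimum principle it is nonnegative. Letting $j \to \infty$ gives $v \geq u_t$, which is \eqref{monotone}. The case $s=0$ follows by Lemma \ref{lemma_torsion}. For a ball, all the functions $f_s$ with $0 \leq s \leq 1$ are equal to $R^2 - |x-x_0|^2$ by \eqref{ball} and Lemma \ref{lemma_torsion}.

Finally, suppose that $f_s(x) = f_t(x)$ for some $x \in D$. By monotonicity the same is true for all intermediate orders, so we may assume that $0<s<t<1$. The function $v - u_t \geq 0$ vanishes at $x$, and \eqref{singular} gives $(-\Delta)^t (v-u_t)(x) \leq 0$. Hence $(-\Delta)^t v(x) = 1$ by \eqref{supersolution}. According to Theorem \ref{thm_order}, $u_s$ agrees almost everywhere with the torsion function of a ball. Since $D = \{u_s > 0\}$, the set $D$ differs from this ball by a null set.
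\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_cones}]
Let $D = \mathcal{C} \cap B_1$. We first verify the known fact that $u_s$ and $H$ are comparable in $\mathcal{C} \cap B_{1/2}$. Choose a nonzero $\psi_- \in C^\infty_c(\mathcal{C} \setminus \overline{B}_2)$ with $0 \leq \psi_- \leq H$. Choose also a smooth $\psi_+ \geq 0$ that vanishes in $B_{1/2}$ and satisfies $\psi_+ = A|x|^{\gamma_s(\mathcal{C})} \geq H$ outside $B_1$. Then $\psi_- \leq H \leq \psi_+$ outside $D$. By \eqref{singular} there are $c, C > 0$ such that $-(-\Delta)^s \psi_- \geq c$ and $-(-\Delta)^s \psi_+ \leq C$ in $B_1$. Dynkin's formula and \eqref{martin} give
\[
c\, u_s(x) \leq \mE_x \psi_-(X_{\tau_D}) \leq H(x) \leq \mE_x \psi_+(X_{\tau_D}) \leq C u_s(x)
\]
for $x \in \mathcal{C} \cap B_{1/2}$.

Fix a unit vector $e \in \mathcal{C}$. It follows that
\[
\log f_s(re) = \frac{\gamma_s(\mathcal{C})}{s} \log r + O(1) \quad \text{as $r \to 0$},
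\]
and similarly for $t$. If $B_\delta(e) \subset \mathcal{C}$, then rescaling \eqref{fzero} shows that
\begin{align*}
\log f_0(re) &= 2 \log (\delta r) + \frac{2}{|S^{n-1}|} \int_{(\mathcal{C} \cap B_{1/r}) \setminus B_\delta(e)} \frac{d\xi}{|e-\xi|^n} \\
&= 2(1-\sigma) \log r + O(1).
\end{align*}
The corollary follows by dividing the inequalities $\log f_0 \geq \log f_s \geq \log f_t$ at the point $re$ by $\log r < 0$ and letting $r \to 0$.
\end{proof}

\end{document}
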